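\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ha}{H}
\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Image}{Im}

\title[Hardy's inequality and Nehari's theorem in the plane]{Hardy's Inequality and Nehari's Theorem for Planar Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^2$ be a bounded convex domain, and let $\kappa\in[0,1]$ be the Assouad dimension of its set of normal directions. We prove that Hardy's inequality
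\[
\int_\Omega\frac{|\hat f(x)|}{|\Omega\cap(2x-\Omega)|}\,dx\leq C\|f\|_{L^1},\qquad \supp\hat f\subset\overline\Omega,
\]
holds if and only if $\kappa<1$. The same criterion decides its $L^q$-analogues for $1<q<2$, and we determine, for every $\Omega$, all valid boundary-weighted Fourier inequalities from $L^q$ to $L^p$ with $p\geq q$. We also find the critical Schatten exponent in Nehari's theorem. Every Hankel operator of class $S^p$ on the Paley--Wiener space of $\Omega$ has a bounded symbol if $p<2+2/\kappa$, and this is false if $p>2+2/\kappa$. The positive results rest on a construction of bounded symbols by a Schur algorithm which runs along $\partial\Omega$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Throughout this article, $\Omega\subset\R^2$ is a bounded open convex set, with no assumption on the regularity of its boundary. Its Paley--Wiener spaces and its boundary weight are
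\[
\PW^q(\Omega)=\{f\in L^q(\R^2):\supp\hat f\subset\overline\Omega\},\qquad \omega_\Omega(x)=|\Omega\cap(2x-\Omega)|.
\]
Bampouras and Perfekt \cite{BP} recently introduced, in any dimension, the $(p,q,d)$ boundary-weighted Fourier inequality
\begin{equation}\label{eq:main}
\int_\Omega\frac{|\hat f(x)|^p}{\omega_\Omega(x)^d}\,dx\leq C\|f\|_{L^q}^p,\qquad f\in\PW^q(\Omega).
\end{equation}
The triple $(1,1,1)$ gives Hardy's inequality and $(2,1,1)$ gives Helson's. By \cite[Theorem 1.1]{BP}, inequality \eqref{eq:main} requires that
\begin{equation}\label{eq:nec}
q\leq2,\qquad p\leq q',\qquad d\leq d_c(p,q)=1-\frac p{q'}.
\end{equation}
The case $q=2$ is elementary, so let $q<2$.

Two kinds of planar domains have been studied in detail. For polygons, Hardy's inequality was proved in \cite{BamHardy}, and the critical inequality $d=d_c$ holds whenever $q\leq p\leq q'$ \cite[Theorem 1.2]{BP}. For the disc, the critical inequality holds when $2\leq p\leq q'$, but a Besicovitch set makes it fail when $p=q$ \cite[Theorems 1.3 and 1.4]{BP}. For general convex sets, Bampouras \cite{BamHelson} has since established Helson's inequality. These results leave open which domains behave like polygons, and which like the disc.

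The answer depends only on the directions of the normals to $\partial\Omega$. At each corner of $\Omega$, the outer unit normals fill an arc of $S^1$. Let $\mathcal N(\Omega)$ be the closed set which remains when the interiors of all these arcs are removed from $S^1$. Equivalently, it consists of the directions near which the support function of $\Omega$ is not linear. We let
\[
\kappa=\kappa(\Omega)\in[0,1]
\]
be the Assouad dimension of $\mathcal N(\Omega)$. This is the infimum of the $a>0$ for which there is a constant $C$ such that, for $0<\delta\leq\delta'$, no arc of length $\delta'$ contains more than $C(\delta'/\delta)^a$ points of $\mathcal N(\Omega)$ that are $\delta$-separated. We have $\kappa<1$ precisely when $\mathcal N(\Omega)$ is \emph{porous}, that is, when every arc has a subarc of comparable length which misses $\mathcal N(\Omega)$; see \cite{Luu}.

\begin{theo}\label{thm:fourier}
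Let $\Omega\subset\R^2$ be a bounded convex domain, and let $1\leq q<2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The critical inequality $(q,q,2-q)$ holds if and only if $\kappa<1$. In particular, Hardy's inequality holds if and only if $\mathcal N(\Omega)$ is porous.
\item The $(q,q,d)$ inequality holds for every $d<2-q$.
\item If $q<p\leq q'$ and $p<\infty$, the $(p,q,d)$ inequality holds if and only if $d\leq d_c(p,q)$.
\end{enumerate}
\end{theo}

For the disc and $q\geq4/3$, part (ii) is \cite[Corollary 1.7]{BP}. Below the diagonal we obtain the following.

\begin{cor}\label{cor:below}
Let $1\leq p<q<2$ and $s=(d_c(p,q)-d)q/(q-p)$. If $\kappa<1$, the $(p,q,d)$ inequality holds if and only if $\omega_\Omega^{s-1}\in L^1(\Omega)$. If $\kappa=1$, this condition is necessary, and it is sufficient that $\omega_\Omega^{s'-1}\in L^1(\Omega)$ for some $s'<s$.
\end{cor}

The inequalities \eqref{eq:main} come from the theory of Hankel operators on $\PW^2(\Omega)$,
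\[
\widehat{\Ha_\phi f}(x)=\int_\Omega\hat\phi(x+y)\hat f(y)\,dy,\qquad x\in\Omega.
\]
One says that \emph{Nehari's theorem holds for $S^p$} if every $\Ha_\phi$ in the Schatten class $S^p$ has a bounded symbol, that is, if there is $\Psi\in L^\infty$ with $\hat\Psi=\hat\phi$ in $2\Omega$. For merely bounded operators this fails for the disc \cite{BrP}, and for every bounded domain that is not a polygon \cite{BamFail}. It always holds for $S^2$ \cite{BamHelson}, while it fails for $S^p$, $p>4$, if $\partial\Omega$ contains a $C^2$ arc of nonzero curvature \cite{BamHardy}. For the quadrant it holds for all $p<\infty$ \cite{BPbmo}. Our second theorem gives the critical exponent of every bounded planar domain.

\begin{theo}\label{thm:nehari}
Let $\Omega\subset\R^2$ be a bounded convex domain and $1\leq p<\infty$. Nehari's theorem holds for $S^p(\PW^2(\Omega))$ if
\[
p<2+\frac2\kappa,
\]
and fails if $p>2+2/\kappa$. When $\kappa=0$, it holds for every $p<\infty$.
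\end{theo}

Comparing the two theorems gives an equivalence in which no geometry appears.

\begin{cor}
Hardy's inequality holds for $\Omega$ if and only if Nehari's theorem holds for $S^p(\PW^2(\Omega))$ for some $p>4$.
\end{cor}

If $\partial\Omega$ contains an arc which has no corners and is not a segment, then $\kappa=1$. Hence Hardy's inequality fails for every $C^1$ domain, and the critical exponent of such a domain is $4$. On the other hand, every value of $\kappa$ occurs. Indeed, let $\mu$ be a finite positive measure whose support $F\subset[-1,1]$ has at least two points. The convex body with support function $\int|y_1+vy_2|\,d\mu(v)$ has $\kappa$ equal to the Assouad dimension of $F$. The middle-thirds Cantor set thus produces a domain which satisfies Hardy's inequality and has critical exponent $2+2\log_23$. The choices $F=\{2^{-k}\}\cup\{0\}$ and $F=\{1/k\}\cup\{0\}$ give two polygons with infinitely many sides, with $\kappa=0$ and $\kappa=1$ respectively.

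We do not decide the endpoint $p=2+2/\kappa$, nor the endpoint in Corollary~\ref{cor:below} when $\kappa=1$. Our method uses the ordering of the boundary curve, and we make no claim in higher dimensions.

By duality, the positive results ask for a bounded function whose Fourier transform is prescribed near $\partial\Omega$, and free outside $\Omega$. The main difficulty is to retain square root cancellation between different directions. Its model is Yudin's version of Paley's inequality for convex curves \cite{Yud}, see also \cite{Fou2}. The use of the Schur algorithm for inequalities of Paley type goes back to Fournier \cite{Fou1}. We run this algorithm with sums of wave packets in place of exponentials, one scale at a time. The scales are then combined through analytic damping factors, in the spirit of McGehee, Pigno and Smith \cite{MPS} and of Jones \cite{Jon}. The damping has to depend on the direction, and we design it so that a summation by parts preserves the cancellation. The negative results adapt the constructions for curved boundaries in \cite{BP} and \cite{BrP,BamHardy}. A different dimension of planar convex domains, which counts caps, appears in the work of Seeger and Ziesler \cite{SZ} on Riesz means.

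\subsection{Organization}
Section~\ref{sec:caps} describes the caps of $\Omega$ and relates them to $\kappa$. In Section~\ref{sec:fail} we disprove the critical diagonal inequalities when $\kappa=1$. Section~\ref{sec:symbols} contains the construction of bounded symbols. It is applied to Fourier inequalities in Section~\ref{sec:fourier} and to Hankel operators in Section~\ref{sec:hankel}.

\section{Caps and the set of normals}\label{sec:caps}

\subsection{Coordinates adapted to a cap}
We write $x=(\xi,\tau)$ for the frequency variable, $(s,t)$ for the space variable, and $e(u)=e^{2\pi iu}$. After a translation and a dilation, $B(0,1)\subset\Omega\subset B(0,R)$. Implied constants may depend on $\Omega$ and on the exponents. For $v\in\R$, let
\[
h(v)=\sup_{(\xi,\tau)\in\Omega}(v\xi-\tau),\qquad D_v(\xi,\tau)=\tau-v\xi+h(v).
\]
Thus $D_v>0$ in $\Omega$, and $\{D_v=0\}$ is the lower supporting line of slope $v$. Let $\mu$ be the positive measure $h''$ and $E=\supp\mu$. Then $v\in E$ exactly when the direction of $(v,-1)$ belongs to $\mathcal N(\Omega)$. We work with slopes $|v|\leq1$, and reach the other supporting lines by rotating $\Omega$ through multiples of $\pi/2$. Bounded subsets of $E$ have Assouad dimension at most $\kappa$, and for one of the four rotations $E\cap[-1,1]$ has dimension exactly $\kappa$.

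For $\rho\geq1$, define $w=w(\rho,v)>0$ by
\begin{equation}\label{eq:w}
h(v+w)+h(v-w)-2h(v)=\int(w-|v'-v|)_+\,d\mu(v')=\frac1\rho.
\end{equation}
As a function of $w\geq0$, the left side is convex, vanishes exactly on $[0,\dist(v,E)]$, and lies between $2w-2h(v)$ and $2Rw$. Together with the integral formula, this gives for $|v|,|v'|\leq1$ that
\begin{gather}
\rho^{-1}\lesssim w(\rho,v)\lesssim1,\qquad w(2\rho,v)\leq w(\rho,v)\leq2w(2\rho,v),\label{eq:w1}\\
|w(\rho,v)-w(\rho,v')|\leq|v-v'|,\label{eq:w2}\\
w(\rho,v)\searrow\dist(v,E)\quad\text{uniformly as }\rho\to\infty.\label{eq:w3}
\end{gather}

By a \emph{cap} we mean a pair $A=(\rho,v)$ with $\rho\in\{1,2,4,\dots\}$ and $|v|\leq1$. We put
\[
w_A=w(\rho,v),\quad \ell_A=\frac1{\rho w_A},\quad |A|=\frac{\ell_A}\rho,\quad \xi_A=\frac{h(v+w_A)-h(v-w_A)}{2w_A},
\]
and introduce the frequency coordinates
\[
(a,b)=\Lambda_A(\xi,\tau)=\Big(\frac{\xi-\xi_A}{\ell_A},\ \rho D_v(\xi,\tau)\Big).
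\]
The affine map $\Lambda_A$ has determinant $|A|^{-1}$. The dual space coordinates are
\[
\sigma=\sigma_A=\ell_A(s+vt),\qquad\theta=\theta_A=t/\rho.
\]

\begin{lm}\label{lem:cap}
The set $\Lambda_A\Omega$ is contained in $\Delta=\{b\geq\max(0,|a|-\frac12)\}$, and $\Lambda_A\Omega\cap\{b<1\}$ contains a disc $Q_A$ of radius $c_0=c_0(\Omega)>0$.
\end{lm}

\begin{proof}
By \eqref{eq:w}, $\rho D_{v\pm w_A}=b\mp a+\frac12$. Hence the three lines bounding $\Delta$ are supporting lines of $\Lambda_A\Omega$. As $\Delta\cap\{b<1\}$ is bounded, it remains to bound the area of $\Lambda_A\Omega\cap\{b<1\}$ from below. Let $P=(a_0,0)$ be a point of contact with $\{b=0\}$. By symmetry we may assume that $a_0\leq0$.

Suppose that $w_A\leq1/(2R)$. Moving from $P$ towards a point of contact with $\{b=a-\frac12\}$, we find a point $P+(\frac12,b_1)\in\Lambda_A\overline\Omega$ with $0\leq b_1\leq\frac12$. Moving towards $\Lambda_A(0)$, and using that $h(v)\geq1$, we find a point $P+(a_1,1)\in\Lambda_A\overline\Omega$ with $|a_1|\leq Rw_A\leq\frac12$. These points span, with $P$, a triangle of area at least $1/8$.

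If $w_A>1/(2R)$, then $|A|\approx\rho^{-2}$. In this case it suffices to note that $\Omega\cap\{\rho D_v<1\}$ contains the image of $B(0,1)$ under a homothety with centre $\Lambda_A^{-1}P$ and ratio comparable to $1/\rho$.
\end{proof}

\subsection{Separated families}
A family of caps is \emph{separated} if, for each $\rho$, the intervals $(v-w_A/4,v+w_A/4)$ of its members $A=(\rho,v)$ are disjoint. If two such intervals meet, then \eqref{eq:w2} gives
\begin{equation}\label{eq:meet}
\tfrac35w_A\leq w_{A'}\leq\tfrac53w_A,\qquad|v-v'|\leq\tfrac23w_A.
\end{equation}
Consequently, if $\rho$ is fixed and $\mathcal A$ is maximal among the separated families with slopes in a set $V\subset[-1,1]$, then
\begin{equation}\label{eq:fill}
\sum_{A\in\mathcal A}w_A\gtrsim|V|.
\end{equation}

\begin{lm}\label{lem:cover}
Fix a maximal separated family of caps for each of the four rotations of $\Omega$. For every $x\in\Omega$, one of these families contains a cap $A=(\rho,v)$ such that $\rho D_v(x)\lesssim1$ and $|A|\lesssim\omega_\Omega(x)$.
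\end{lm}

\begin{proof}
By the Brunn--Minkowski inequality, $\omega_\Omega^{1/2}$ is concave in $\Omega$. There is therefore an open half-plane $H$, with $x\in\partial H$, on which $\omega_\Omega\leq\omega_\Omega(x)$. By John's theorem, $\Omega\cap H$ contains an ellipse of area $|\Omega\cap H|/4$. Evaluating $\omega_\Omega$ at its centre gives $|\Omega\cap H|\leq4\omega_\Omega(x)$.

After a rotation, $H=\{D_v<D_v(x)\}$ with $|v|\leq1$. Take the least dyadic $\rho\geq1$ with $\rho D_v(x)\geq1$. By Lemma~\ref{lem:cap}, the cap $A=(\rho,v)$ has both properties. The maximal family contains a cap $(\rho,v')$ satisfying \eqref{eq:meet}. It also has both properties, because $D_{v'}+D_{2v-v'}\leq2D_v+1/\rho$ by \eqref{eq:w}.
\end{proof}

We say that $A=(\rho,v)$ has \emph{type} $(\rho,w)$ if $w\in2^{\Z}$ and $w\leq w_A<2w$. Given $K\geq1$, the \emph{band} $[\xi_A^-,\xi_A^+]$ of $A$ is the projection of $\overline\Omega\cap\{\rho D_v\leq K\}$ on the $\xi$-axis. By Lemma~\ref{lem:cap}, it lies within $2K\ell_A$ of $\xi_A$ and contains a point within $\ell_A/2$ of $\xi_A$. For $L\geq0$, a sequence of caps $A_k=(\rho,v_k)$ of the same type $(\rho,w)$ is \emph{$L$-sparse} if, for all $k$,
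\begin{equation}\label{eq:sparse}
v_k-v_{k-1}\geq w,\qquad\xi_{A_k}^--\xi_{A_{k-1}}^+\geq\frac{L+2K}{\rho w}.
\end{equation}

\begin{lm}\label{lem:count}
Let $\mathcal A$ be a separated family of caps of one type $(\rho,w)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\epsilon>0$ and $Y\geq1$, an interval of length $Yw$ contains at most $C_\epsilon Y^{\kappa+\epsilon}$ of their slopes.
\item $\mathcal A$ can be partitioned into $O(L+K)$ sequences which are $L$-sparse.
\end{enumerate}
\end{lm}

\begin{proof}
The slopes are $w/2$-separated, and they lie within $2w$ of $E$ by \eqref{eq:w3}. This gives (i).

For (ii), order the caps by slope. By \eqref{eq:w}, each interval $I_A=(v-w_A,v+w_A)$ has $\mu(I_A)\geq\ell_A\geq1/(2\rho w)$, and these intervals have bounded overlap. Since $\xi_A$ is the average of $h'$ over $I_A$, the difference $\xi_{A'}-\xi_A$ is at least the mass of $\mu$ between $I_A$ and $I_{A'}$. If $A'$ comes $k\geq20$ places after $A$, it follows that $\xi_{A'}-\xi_A\gtrsim k/(\rho w)$. Now split the sequence into residue classes modulo an integer which is a large multiple of $L+K$.
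\end{proof}

\section{Domains with non-porous normals}\label{sec:fail}

We first prove the negative part of Theorem~\ref{thm:fourier}. The argument is that of \cite[Section 6.1]{BP}, except that our tubes have a common length but unrelated widths.

\begin{prop}\label{prop:fail}
If $\kappa=1$, the $(q,q,2-q)$ inequality fails for every $1\leq q<2$.
\end{prop}

\begin{proof}
After a rotation, $E\cap[-1,1]$ is not porous. Given $\epsilon>0$, there is then an interval $V\subset[-1,1]$ on which $\dist(\cdot,E)\leq\epsilon|V|$. By \eqref{eq:w3} we can fix $\rho$ so that $w(\rho,\cdot)\leq2\epsilon|V|$ on $V$. Let $\mathcal A$ be a maximal separated family of caps $(\rho,v)$ with $v\in V$. By \eqref{eq:fill},
\[
S:=\sum_{A\in\mathcal A}|A|^{-1}=\rho^2\sum_{A\in\mathcal A}w_A\gtrsim\rho^2|V|.
\]

Fix a nonzero Schwartz function $\varphi$ with $\supp\hat\varphi\subset B(0,c_0/2)$, and let $z_A$ be the centre of $Q_A$. For points $y_A\in\R^2$ to be chosen, define $\phi_A\in\PW^q(\Omega)$ by
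\[
\hat\phi_A(x)=|A|^{-1}\hat\varphi(\Lambda_Ax-z_A)\,e(-x\cdot y_A).
\]
Then $|\phi_A|$ is the translate by $y_A$ of $|\varphi(\sigma_A,\theta_A)|$. On the support of $\hat\phi_A$ we have $\omega_\Omega\leq2|\Omega\cap\{\rho D_v\leq1\}|\lesssim|A|$.

These supports have bounded overlap. Indeed, suppose that $x$ lies in those of $A=(\rho,v)$ and $A'=(\rho,v')$. The affine function $\rho D_{v'}\circ\Lambda_A^{-1}$ is nonnegative on $B(\Lambda_Ax,c_0/2)$ and at most $1$ at the centre. Its $a$-derivative $(v-v')/w_A$ is therefore bounded. By symmetry, $|v-v'|\lesssim\min(w_A,w_{A'})$, and by \eqref{eq:w2} and separation this leaves $O(1)$ choices of $A'$.

Suppose that the inequality holds. Apply it to $\sum\pm\phi_A$ and use Khintchine's inequality on both sides. Let $U=\bigcup_A\big(y_A+\{|\sigma_A|,|\theta_A|\leq L\}\big)$. H\"older's inequality on $U$, and the decay of $\varphi$ off $U$, give
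\[
S\lesssim\int\Big(\sum_A|\phi_A|^2\Big)^{q/2}\lesssim|U|^{1-q/2}S^{q/2}+L^{-1}S.
\]
Fixing a large $L$, independent of $\epsilon$, we obtain $|U|\gtrsim\rho^2|V|$.

Pick $v_0\in V$ and use the coordinates $s'=(s+v_0t)/(L\rho|V|)$, $t'=t/(L\rho)$. Each set in the union $U$ lies in a translate of $\{|t'|\leq1,\ |s'+v't'|\leq2\epsilon\}$, for some $|v'|\leq1$. We can thus choose the $y_A$ so that $U$ lies in the $2\epsilon$-neighbourhood of a fixed compact Besicovitch set of measure zero. Then $|U|=o(1)\rho^2|V|$ as $\epsilon\to0$, a contradiction.
\end{proof}

\section{The construction of bounded symbols}\label{sec:symbols}

Let $f\in\mathcal F^{-1}C_c^\infty(\Omega)$. For a cap $A=(\rho,v)$, define $f_A$ and $u_A$ by
\[
\hat f_A=\hat f\circ\Lambda_A^{-1},\qquad\hat u_A(a,b)=e^{-2\pi b}\hat f_A(a,b).
\]
Then $f=|A|\,e_A\,f_A(\sigma_A,\theta_A)$, where $e_A(s,t)=e(\xi_A(s+vt)-th(v))$. Moreover, $f_A$ is analytic in $\Image\theta>0$, and $u_A(\sigma,\theta)=f_A(\sigma,\theta+i)$.

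We call a bounded function $G$ on $\R^2$ \emph{analytic along $v$} if $t\mapsto G(s_0-vt,t)$ belongs to $H^\infty$ of the upper half-plane for every $s_0$. These lines are the level sets of $\sigma_A$. Write $G$ in the coordinates of $A$, and let $P(\theta)=\pi^{-1}(1+\theta^2)^{-1}$. For bounded $g$ and $\theta_1\in\R$, the Poisson formula gives
\begin{equation}\label{eq:poisson}
\iint f\,\overline{e_A\,g(\sigma)}\,G\,P(\theta-\theta_1)\,ds\,dt=\int u_A(\sigma,\theta_1)\,\overline{g(\sigma)}\,G(\sigma,\theta_1+i)\,d\sigma.
\end{equation}
So a test function for $u_A$ may be multiplied, at little cost, by any such $G$ which is close to $1$ when $\Image t=\rho$. We shall use this freedom twice.

Fix $K\geq1$. Let $\Pi_A$ be the Fourier projection, in the variable $\sigma$, on the interval of those $a$ for which $\xi_A+\ell_Aa$ is in the band of $A$.

\subsection{A Schur algorithm along the boundary}
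In the next lemma we write $k$ for the subscript $A_k$.

\begin{lm}\label{lem:schur}
Let $0<\eta\leq1/2$, and let $A_1,\dots,A_N$ be $L$-sparse of type $(\rho,w)$, where $L=\log(1/\eta)$. Let $g_k=\Pi_kg_k\in L^2(\R)$ and $\psi_k=\overline{e_k\,g_k(\sigma_k)}$. Suppose that $\gamma_k$ are bounded analytic functions on the closed upper half-plane such that $|g_k|^2\leq\Real\gamma_k$ on $\R$, and
\begin{equation}\label{eq:load}
\sum_{k\geq j}\ \sup\Big\{|\gamma_k(z)|:\Image z=\frac{v_k-v_j}{w_k}\Big\}\leq\frac\eta4,\qquad1\leq j\leq N.
\end{equation}
Then there are functions $R_j$, analytic along $v_j$, with $|R_j-1|\leq2\eta$ when $\Image t=\rho$, such that the sums $\Phi^l=\sum_{j\geq l}\psi_jR_j$ satisfy
\begin{equation}\label{eq:schurbounds}
|\Phi^l|\leq\min\Big(1,\sum_k|\psi_k|\Big),\qquad\int|\Phi^1(s,t)|^2\,ds\leq4\sum_k\int|\psi_k(s,t)|^2\,ds
\end{equation}
for all $l$ and $t$.
\end{lm}

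\begin{proof}
The term $k=j$ of \eqref{eq:load} shows that $|\psi_j|\leq1/2$. Put $\alpha_k=\exp(-\gamma_k(\sigma_k))$, so that $|\alpha_k|^2(1+|\psi_k|^2)\leq1$. At each point of $\R^2$, consider the M\"obius map
\[
S_k(z)=\alpha_k\psi_k+\frac{\alpha_k^2z}{1+\alpha_k\overline{\psi_k}z}.
\]
With $z_0=\alpha_k\psi_k$, $\upsilon=\alpha_k/\overline{\alpha_k}$ and $\varrho=|\alpha_k|^2/(1-|z_0|^2)\in(0,1]$, we have
\begin{equation}\label{eq:convex}
S_k(z)=(1-\varrho)z_0+\varrho\,\frac{z_0+\upsilon z}{1+\overline{z_0}\upsilon z}.
\end{equation}
Hence $S_k$ maps the unit disc into itself, and $|S_k(z)|\leq|\psi_k|+|z|$ there. Define
\[
\Phi_{l-1}^l=0,\qquad\Phi_k^l=S_k(\Phi_{k-1}^l),\qquad\zeta_k^l=\alpha_k\overline{\psi_k}\,\Phi_{k-1}^l,\qquad k\geq l.
\]
Subtracting the recursions for $l=j$ and $l=j+1$ gives
\[
\Phi_N^j-\Phi_N^{j+1}=\psi_jR_j,\qquad R_j:=\alpha_j\prod_{k>j}\frac{\alpha_k^2}{(1+\zeta_k^j)(1+\zeta_k^{j+1})}.
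\]
Thus $\Phi^l=\Phi_N^l$, and the first bound in \eqref{eq:schurbounds} follows.

To study $R_j$, fix $j$ and restrict all functions to a line $(s_0-v_jt,t)$. For $k\geq j$ we then have $\alpha_k\in H^\infty$. The function $\overline{\psi_k}\,e(h(v_j)t)$ has its spectrum in $[\lambda_k^-,\lambda_k^+]$, where $\lambda_k^\pm=\lambda_k(\xi_k^\pm)$ and
\[
\lambda_k(\xi)=(v_k-v_j)\xi-h(v_k)+h(v_j)=D_{v_j}(\xi,\tau)-D_{v_k}(\xi,\tau).
\]
Convexity puts these intervals in increasing order. To see this, let $k>j$ and choose $x=(\xi_k^-,\tau)\in\overline\Omega$ with $\rho D_{v_k}(x)\leq K$. Lemma~\ref{lem:cap} and \eqref{eq:sparse} give $\rho D_{v_{k-1}}(x)\geq L+2K-1$. Therefore
\begin{equation}\label{eq:gap}
\begin{split}
\lambda_k^--\lambda_{k-1}^+&=D_{v_{k-1}}(x)-D_{v_k}(x)+(v_{k-1}-v_j)(\xi_k^--\xi_{k-1}^+)\\
&\geq L(k-j)/\rho.
\end{split}
\end{equation}

We claim that, for $l\in\{j,j+1\}$ and $k\geq j$,
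\begin{equation}\label{eq:ind}
e\big((\lambda_k^+-h(v_j))t\big)\,\Phi_k^l\in H^\infty.
\end{equation}
This is clear for $k=j$. If it holds for $k-1$, then $\zeta_k^l\in e((\lambda_k^--\lambda_{k-1}^+)t)H^\infty$. Since $|\zeta_k^l|\leq1/2$ on the real line, \eqref{eq:gap} shows that $(1+\zeta_k^l)^{-1}\in H^\infty$. Now \eqref{eq:ind} follows from $\Phi_k^l=\alpha_k\psi_k+\alpha_k^2\Phi_{k-1}^l/(1+\zeta_k^l)$.

It follows that $R_j$ is analytic along $v_j$. When $\Image t=\rho$, we have $|\zeta_k^l|\leq\frac12e^{-2\pi L(k-j)}$ and $\Image\sigma_k=(v_k-v_j)/w_k$. So \eqref{eq:load} gives $|\log R_j|\leq\eta$, and hence $|R_j-1|\leq2\eta$.

The last estimate is a form of the nonlinear Plancherel identity, cf.\ \cite{TT}. Fix $t$ and regard all functions as functions of $s$. Then $\alpha_k\in H^\infty$, and $\overline{\psi_k}$ has its spectrum in $[\xi_k^-,\xi_k^+]$. The same induction shows that $\zeta_k^1\in H^\infty$. Being a product of two $L^2$-functions, $\zeta_k^1$ is also integrable. Thus $\log(1+\zeta_k^1)\in H^1$, and $\int\log|1+\zeta_k^1|\,ds=0$. The function $Q(z)=-\log(1-|z|^2)$ is convex and nonnegative, so \eqref{eq:convex} yields
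\[
Q(\Phi_k^1)\leq Q(\Phi_{k-1}^1)+2Q(\alpha_k\psi_k)+2\log|1+\zeta_k^1|.
\]
Sum over $k$ and integrate, using that $|z|^2\leq Q(z)$ and $Q(\alpha_k\psi_k)\leq2|\psi_k|^2$.
\end{proof}

\subsection{Combining the scales}
A \emph{tile} is a triple $T=(A,m,n)$, where $A$ is a cap and $m,n\in\Z$. We think of it as the set $\{m\leq\sigma_A\leq m+1,\ n\leq\theta_A\leq n+1\}$, of area $|T|=|A|^{-1}$. Its coefficient is
\[
c_T=\int_n^{n+1}\int_m^{m+1}|\Pi_Au_A|\,d\sigma\,d\theta.
\]

Let $\mathcal T$ be a finite set of tiles whose caps form a separated family, and let $J_A$ be the number of its tiles with cap $A$. We consider two situations, with parameters $Z,J\geq1$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\kappa<1$ and $\max_AJ_A\leq Z$. In this case we put $M=Z^\kappa$.
\item $\sum_AJ_A\leq Z$ and $\max_AJ_A\leq J$. In this case we put $M=\min(Z^{\kappa/(1+\kappa)},J)$.
\end{enumerate}
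Note that (a) places no restriction on the number of caps.

\begin{prop}\label{prop:main}
Let $1<r<\infty$, $K\geq1$ and $\eta_0>0$, and let $\epsilon>0$ be sufficiently small in terms of $r$ and $\kappa$. In both situations there is a function $\Psi$ such that
\begin{gather}
\sum_{T\in\mathcal T}c_T\leq\Real\int f\Psi+\eta_0Z^{-\epsilon}\sum_AJ_A^{1/r'}\|u_A\|_{L^r},\label{eq:test}\\
\|\Psi\|_{L^\infty}\leq CZ^{3\epsilon}M^{1/2},\qquad\|\Psi\|_{L^2}\leq CZ^{3\epsilon}\Big(\sum_{T\in\mathcal T}|T|\Big)^{1/2},\label{eq:norms}
\end{gather}
where $C$ depends only on $\Omega$, $r$, $K$, $\epsilon$ and $\eta_0$.
\end{prop}

\begin{proof}
Put $\beta=1-\epsilon$ and $\eta=\eta_1Z^{-2\epsilon}$, where $\eta_1\in(0,1/2)$ will be a small multiple of $\eta_0$. The implied constants below do not depend on $\eta_1$.

Let $H$ be a positive integer, to be chosen in Step 2. By Lemma~\ref{lem:count}, the caps of each type split into $O(\log(1/\eta))$ sequences which are $\log(1/\eta)$-sparse. We call these sequences \emph{clusters}, and number the clusters of each type. The \emph{colour} of a cluster of type $(\rho,w)$ consists of its number and of the residues of $\log_2\rho$ and $\log_2w$ modulo $H$. Until the last paragraph of the proof, we consider only the clusters and tiles of one colour. We also fix $\theta_0\in[0,1)$, and write $P_n=P(\theta-\theta_0-n)$.

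\emph{Step 1: one cluster.} Let $A_1,\dots,A_N$ be a cluster of type $(\rho,w)$, and let $n\in\Z$. Put $\mathcal M_k=\{m:(A_k,m,n)\in\mathcal T\}$. Let $\chi_k$ be the complex sign of $\Pi_ku_k(\cdot,\theta_0+n)$ on $\mathcal M_k+[0,1)$, and zero elsewhere. For $0<\delta\leq1$, define
\[
g_k=\delta\,\Pi_k\chi_k,\qquad\gamma_k^0(z)=\sum_{m\in\mathcal M_k}(1-i(z-m))^{-\beta}.
\]
Since $\Pi_k$ is a convolution with a kernel of size $O((1+|\sigma|)^{-1})$,
\begin{equation}\label{eq:g}
|g_k(\sigma)|\lesssim\delta\sum_{m\in\mathcal M_k}(1+|\sigma-m|)^{-1}.
\end{equation}
For $\Image z\geq0$, each term of $\gamma_k^0$ lies in the sector $|\arg|\leq\beta\pi/2$, so its real part is comparable to its modulus. Moreover,
\[
|\gamma_k^0(z)|\lesssim\min\big(Z^\epsilon,\ J_{A_k}(\Image z)^{-\beta}\big).
\]
It follows that $|g_k|^2\leq\Real\gamma_k$ on $\R$, with $\gamma_k=C\delta^2Z^\epsilon\gamma_k^0$.

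We estimate the sum in \eqref{eq:load} for $\gamma_k^0$ by splitting it at $v_k-v_j=Yw$ and using Lemma~\ref{lem:count}(i). In situation (a), take $Y=Z$. The sum is at most a constant times
\[
Z^\epsilon Z^{\kappa+\epsilon}+Z\sum_{2^l\geq Z}2^{l(\kappa+\epsilon-\beta)}\lesssim Z^{\kappa+2\epsilon}.
\]
In situation (b), take $Y=Z^{1/(1+\kappa)}$, which gives
\[
Z^\epsilon Y^{\kappa+\epsilon}+ZY^{-\beta}\lesssim Z^{\kappa/(1+\kappa)+2\epsilon}.
\]
In that situation $N\leq Z$, so the sum is also $\lesssim J\sum_{k\leq Z}k^{-\beta}\lesssim JZ^\epsilon$. In both cases it is $O(MZ^{2\epsilon})$. Hence \eqref{eq:load} holds with
\[
\delta^2=c\,\eta\,M^{-1}Z^{-3\epsilon},
\]
for a small constant $c$. We denote the functions given by Lemma~\ref{lem:schur} by $\psi_{A,n}$, $R_{A,n}$ and $\Phi_n^l$.

\emph{Step 2: damping factors.} Let $\nu=(1-\kappa)/2$ in situation (a), and $\nu=1/2$ in situation (b). We assume that $\epsilon\leq\nu/8$. Order the clusters $\mathcal C_1,\mathcal C_2,\dots$ so that $\rho w^{\nu/2}$ is nonincreasing. For a tile $T=(A,m,n)$, put
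\begin{align*}
d_T&=(1+|\sigma_A-m|+|\theta_A-n|)^{-\beta},\\
\Gamma_T^\pm&=\big((1\mp i(\sigma_A-m))^\beta+(1-i(\theta_A-n))^\beta\big)^{-1}.
\end{align*}
Then $\Gamma_T^+$ is analytic along all slopes not exceeding that of $A$, and $\Gamma_T^-$ is analytic along all larger slopes. Both powers lie in the sector $|\arg|\leq\beta\pi/2$. Consequently
\[
\Real\Gamma_T^\pm\approx|\Gamma_T^\pm|\approx d_T,
\]
and this remains true for $\Image t>0$ on the respective lines.

Let $\Sigma_k$ be the sum of $d_T$ over the tiles of $\mathcal C_k$, and let $\Sigma_k^>=\sum_{k'>k}\Sigma_{k'}$. For $A=(\rho,v)\in\mathcal C_k$, let $G_A$ be the sum of $\Gamma_{T'}^\pm$ over the tiles $T'$ of all later clusters, each sign chosen to give analyticity along $v$. Then $\Real G_A\approx\Sigma_k^>$ on $\R^2$. We claim that, in the coordinates of $A$,
\begin{equation}\label{eq:small}
\int\frac{|G_A(\sigma,\theta+i)|}{1+|\sigma-m|}\,d\sigma\lesssim Z\,2^{-cH},\qquad m,\theta\in\R.
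\end{equation}

Let $\mathcal C_k$ have type $(\rho,w)$, and let $T'$ be a tile of slope $v'$ in a later cluster, of type $(x\rho,yw)$. At the point $(\sigma,\theta+i)$, the two coordinates of $T'$ have imaginary parts of size $|v'-v|/(xyw)$ and $1/x$. The first of them changes with $\sigma$ at a rate comparable to $1/(xy)$. Hence, for some $\sigma_*\in\R$,
\[
|\Gamma_{T'}^\pm(\sigma,\theta+i)|\lesssim(xy)^\beta\Big(|\sigma-\sigma_*|+y+\frac{|v'-v|}w\Big)^{-\beta}.
\]
By rearrangement, the contribution of $T'$ to \eqref{eq:small} is largest when $\sigma_*=m$, and it is
\[
\lesssim(xy)^\beta\Big(1+y+\frac{|v'-v|}w\Big)^{\epsilon-\beta}.
\]
In situation (b) the later cluster has at most $Z$ tiles. In situation (a), Lemma~\ref{lem:count}(i) shows that it has $\lesssim Z(2^l(1+1/y))^{\kappa+\epsilon}$ tiles with $|v'-v|\leq2^l(1+y)w$, and we sum over $l\geq0$. In either case, its total contribution is
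\[
\lesssim Zx^\beta\min(y^\nu,y^\epsilon)\leq Z\,(xy^{\nu/2})^\beta\min(y,1/y)^{\nu/4}.
\]
By the ordering, $xy^{\nu/2}\leq1$. The last expression therefore decays exponentially in $|\log x|+|\log y|$. Different later clusters give different points $(\log_2x,\log_2y)$ of $H\Z^2\setminus\{0\}$, and \eqref{eq:small} follows. We now fix $H\lesssim\log(Z/\eta)$ so that the left side of \eqref{eq:small} is at most $\min(\eta^{r'},\delta^2)$.

\emph{Step 3: the size of the symbol.} Define
\[
\Theta=\sum_A\sum_nP_n\,\psi_{A,n}\,R_{A,n}\,e^{-G_A},
\]
where $P_n$ is taken in the coordinates of $A$. As $A$ runs through $\mathcal C_k$ in order of increasing slope, each sign in the definition of $G_A$ changes at most once. So, at every point of $\R^2$, the sequence $e^{-G_A}$ is bounded by $e^{-c\Sigma_k^>}$ and has total variation $\lesssim\Sigma_k^>e^{-c\Sigma_k^>}$. Summation by parts and \eqref{eq:schurbounds} give
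\begin{equation}\label{eq:abel}
|\Theta|\lesssim\sum_k(X_k+Y_k\Sigma_k^>)\,e^{-c\Sigma_k^>},
\end{equation}
where, for the cluster $\mathcal C_k$,
\[
X_k=\sum_nP_n|\Phi_n^1|,\qquad Y_k=\sum_nP_n\min\Big(1,\sum_{A\in\mathcal C_k}|\psi_{A,n}|\Big).
\]
By \eqref{eq:schurbounds} and \eqref{eq:g}, $X_k\leq Y_k\lesssim\min(1,\Sigma_k)$. The right side of \eqref{eq:abel} is therefore at most a constant times
\[
\sum_k\big(1-e^{-c\Sigma_k/2}\big)e^{-c\Sigma_k^>/2}\leq1.
\]
Thus $\|\Theta\|_{L^\infty}\lesssim1$.

Using this bound for the terms $Y_k\Sigma_k^>$, and $X_k\sum_{k'>k}X_{k'}\lesssim Y_k\Sigma_k^>$ for the others, we also obtain
\[
|\Theta|^2\lesssim\sum_k\big(X_k^2+Y_k\Sigma_k^>\big).
\]
By \eqref{eq:schurbounds} and $\|g_j\|_{L^2}^2\leq\delta^2\#\mathcal M_j$, the integral of $X_k^2$ is $\lesssim\delta^2\sum|T|$, summed over the tiles of $\mathcal C_k$. By \eqref{eq:g} and the Poisson formula for $\Real G_A$,
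\[
\int Y_k\Sigma_k^>\lesssim\sum_{T=(A,m,n)}|T|\int\frac{\Real G_A(\sigma,\theta_0+n+i)}{1+|\sigma-m|}\,d\sigma\leq\delta^2\sum_T|T|,
\]
with the same range of summation. Thus $\|\Theta\|_{L^2}^2\lesssim\delta^2\sum_{T\in\mathcal T}|T|$.

\emph{Step 4: the pairing.} We apply \eqref{eq:poisson} with $G=R_{A,n}e^{-G_A}$. The term $(A,n)$ of $\delta^{-1}\int f\Theta$ equals
\[
\int u_A(\sigma,\theta_0+n)\,\overline{\Pi_A\chi(\sigma)}\,G(\sigma,\theta_0+n+i)\,d\sigma,
\]
where $\chi$ and $\mathcal M$ are the function and the set from Step 1. If $G$ is replaced by $1$, this is the integral of $|\Pi_Au_A(\cdot,\theta_0+n)|$ over $\mathcal M+[0,1)$.

At the points in question, $|G-1|\leq2\eta+\min(2,|G_A|)$. By the choice of $H$, the $L^{r'}$-norm of $G-1$ on each unit interval is $O(\eta)$. Young's inequality on $\Z$ shows that the sum in \eqref{eq:g} has $L^{r'}$-norm $\lesssim(\#\mathcal M)^{1/r'+\epsilon}$, and this sum is essentially constant on unit intervals. The error made in replacing $G$ by $1$ is therefore
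\[
\lesssim\eta Z^\epsilon(\#\mathcal M)^{1/r'}\|u_A(\cdot,\theta_0+n)\|_{L^r(\R)}.
\]
Sum over $A$ and $n$, and average over $\theta_0$. The main terms give $\sum c_T$. By H\"older's inequality, the errors give at most $C\eta_1Z^{-\epsilon}\sum_AJ_A^{1/r'}\|u_A\|_{L^r}$. Choose $\eta_1$ with $C\eta_1\leq\eta_0$. For some $\theta_0$, the function $\delta^{-1}\Theta$ then satisfies \eqref{eq:test} for the tiles of our colour.

Finally, let $\Psi$ be the sum of these functions over the $O(\log^3(Z/\eta))$ colours. Since $\delta^{-1}\approx\eta_1^{-1/2}M^{1/2}Z^{5\epsilon/2}$, Step 3 gives \eqref{eq:norms}.
\end{proof}

\section{Boundary-weighted Fourier inequalities in the plane}\label{sec:fourier}

\subsection{An embedding theorem}
For $f\in\mathcal F^{-1}C_c^\infty(\Omega)$, let
\[
\|f\|_{p,q,r}=\sup_{\mathcal A}\Big(\sum_{A\in\mathcal A}\big(|A|^{1/q'}\|u_A\|_{L^r}\big)^p\Big)^{1/p},
\]
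where the supremum is over finite separated families. By a change of variables,
\begin{equation}\label{eq:unorm}
\|u_A\|_{L^r}=|A|^{-1/r'}\big\|\mathcal F^{-1}(e^{-2\pi\rho D_v}\hat f)\big\|_{L^r}.
\end{equation}
The functions $D_v$ are uniformly positive on $\supp\hat f$, so \eqref{eq:unorm} decays exponentially in $\rho$. In view of \eqref{eq:w1}, $\|f\|_{p,q,r}$ is finite.

\begin{theo}\label{thm:embed}
We have $\|f\|_{p,q,r}\lesssim\|f\|_{L^q}$ in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $r=2$, $1\leq p=q<2$ and $\kappa<1$.
\item $r=2$ and $1\leq q<p\leq2$.
\item $q=1$, $1<p=r<\infty$ and $1/r'>\kappa/(2+2\kappa)$.
\end{enumerate}
\end{theo}

We first pass from $u_A$ to the coefficients $c_A=(c_{(A,m,n)})_{m,n\in\Z}$.

\begin{lm}\label{lem:reduce}
Let $1\leq p<\infty$, $1<r<\infty$ and $1\leq q\leq r$. If $K$ is large enough, then
\[
\|f\|_{p,q,r}\lesssim\|f\|_{L^q}+\sup_{\mathcal A}\Big(\sum_{A\in\mathcal A}\big(|A|^{1/q'}\|c_A\|_{\ell^r}\big)^p\Big)^{1/p}.
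\]
\end{lm}

\begin{proof}
Let $u_A^\flat(\sigma,\theta)=f_A(\sigma,\theta+i/2)$. By M.~Riesz's theorem, $\Pi_A$ is bounded on $L^r$, uniformly in $A$ and $K$. The spectrum of $(1-\Pi_A)u_A^\flat$ lies in $\{b\geq K\}$, where $e^{-\pi b}=e^{-\pi K}e^{-\pi|b-K|}$. Thus
\[
\|(1-\Pi_A)u_A\|_{L^r}\lesssim e^{-\pi K}\|u_A^\flat\|_{L^r}.
\]
On $\Delta$, the multiplier $e^{-\pi b}$ agrees with a Schwartz function. Hence the suprema of $|\Pi_Au_A|$ over the unit squares have $\ell^r$-norm $\lesssim\|u_A^\flat\|_{L^r}$, and H\"older's inequality gives
\[
\|\Pi_Au_A\|_{L^r}^r\lesssim\|c_A\|_{\ell^r}\|u_A^\flat\|_{L^r}^{r-1}.
\]
So for every $\delta>0$ and all large $K$, we have $\|u_A\|_{L^r}\leq C_\delta\|c_A\|_{\ell^r}+\delta\|u_A^\flat\|_{L^r}$.

Let $\mathcal A$ be separated. It has $O(1)$ caps with $\rho=1$, and for these $\|u_A^\flat\|_{L^r}\lesssim\|f\|_{L^q}$. If $\rho\geq2$, let $A'=(\rho/2,v)$. By \eqref{eq:w1} and \eqref{eq:unorm}, $|A'|\approx|A|$ and $\|u_A^\flat\|_{L^r}\approx\|u_{A'}\|_{L^r}$. By \eqref{eq:w1} and \eqref{eq:w2}, the intervals $(v-w_{A'}/4,v+w_{A'}/4)$ have bounded overlap for each $\rho$, so the caps $A'$ form $O(1)$ separated families. The terms $u_A^\flat$ therefore contribute at most $C\delta(\|f\|_{p,q,r}+\|f\|_{L^q})$, and we choose $C\delta\leq1/2$.
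\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Fix $K$ as in Lemma~\ref{lem:reduce}, and a finite separated family $\mathcal A$. It is enough to show that, for every $\eta_0>0$,
\begin{equation}\label{eq:goal}
\Big(\sum_{A\in\mathcal A}\big(|A|^{1/q'}\|c_A\|_{\ell^r}\big)^p\Big)^{1/p}\leq C_{\eta_0}\|f\|_{L^q}+C\eta_0\|f\|_{p,q,r},
\end{equation}
with $C$ independent of $\eta_0$. Below, $J$, $N$ and $Z$ run through the powers of two. For a nonincreasing sequence $x_k\geq0$ and $p_1,p_2\geq1$, a decomposition into dyadic blocks gives
\begin{equation}\label{eq:blocks}
\|x\|_{\ell^{p_2}}\leq\sum_NN^{1/p_2-1/p_1}\Big(\sum_{k\leq N}x_k^{p_1}\Big)^{1/p_1}.
\end{equation}

In case (iii), apply Proposition~\ref{prop:main}, in situation (b), to the $Z$ largest coefficients $c_T$. By H\"older's inequality their sum is at most
\[
C_{\eta_0}Z^{3\epsilon+\kappa/(2+2\kappa)}\|f\|_{L^1}+\eta_0Z^{1/r'-\epsilon}\|f\|_{r,1,r}.
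\]
Multiply by $Z^{-1/r'}$ and sum. If $\epsilon$ is small, \eqref{eq:blocks} gives \eqref{eq:goal}.

Now let $r=2$. Let $s_A(J)$ be the sum of the $J$ largest entries of $c_A$, and put
\[
x_A^J=|A|^{1/q'}J^{-1/2}s_A(J),\qquad y_A=|A|^{1/q'}\|u_A\|_{L^2}.
\]
By \eqref{eq:blocks}, the left side of \eqref{eq:goal} is at most $\sum_J\|x^J\|_{\ell^p(\mathcal A)}$. Let $\mathcal B\subset\mathcal A$ have at most $N$ elements. In case (i) we use situation (a) with $Z=J$, and in case (ii) we use situation (b) with $Z=NJ$. We claim that
\begin{equation}\label{eq:lq}
\|x^J\|_{\ell^q(\mathcal B)}\leq C_{\eta_0}Z^{3\epsilon}\Big(\frac MJ\Big)^{1/2-1/q'}\|f\|_{L^q}+2\eta_0Z^{-\epsilon}\|y\|_{\ell^q(\mathcal B)}.
\end{equation}

For $q=1$ this is Proposition~\ref{prop:main}. For $q>1$, let $\lambda_A>0$ satisfy $\sum_{\mathcal B}\lambda_A^{q'}=1$, and let $\mathcal B_k$ consist of the caps with $2^{k-1}<\lambda_A|A|^{1/q'}\leq2^k$. Let $\Psi_k$ be given by the proposition for the $J$ largest coefficients of each cap in $\mathcal B_k$. Then
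\[
\sum_{A\in\mathcal B}\lambda_Ax_A^J\leq J^{-1/2}\|f\|_{L^q}\Big\|\sum_k2^k\Psi_k\Big\|_{L^{q'}}+2\eta_0Z^{-\epsilon}\|y\|_{\ell^q(\mathcal B)}.
\]
Since $q'>2$, we have $(\sum2^kz_k)^{q'}\lesssim\sum2^{kq'}z_k^2$ whenever $0\leq z_k\leq1$. Indeed, if the right side equals $B^{q'}$, then $z_k\leq\min(1,(2^{-k}B)^{q'/2})$. With \eqref{eq:norms}, this yields
\begin{align*}
\Big\|\sum_k2^k\Psi_k\Big\|_{L^{q'}}&\leq C_{\eta_0}Z^{3\epsilon}M^{1/2-1/q'}\Big(\sum_k2^{kq'}\sum_{A\in\mathcal B_k}\frac J{|A|}\Big)^{1/q'}\\
&\leq2C_{\eta_0}Z^{3\epsilon}M^{1/2-1/q'}J^{1/q'},
\end{align*}
and \eqref{eq:lq} follows by duality.

In case (i), $M/J=J^{\kappa-1}$. We take $\mathcal B=\mathcal A$ and $\epsilon$ small, and sum \eqref{eq:lq} over $J$.

In case (ii), $M/J\leq\min(1,N/J)^{1/2}$. Let $\mathcal B$ carry the $N$ largest values of $x_A^J$, and use \eqref{eq:blocks} once more. With $c=\frac14-\frac1{2q'}>0$, we find that $\sum_J\|x^J\|_{\ell^p}$ is at most
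\[
\sum_{N,J}\Big(C_{\eta_0}N^{1/p-1/q}(NJ)^{3\epsilon}\min(1,N/J)^c\,\|f\|_{L^q}+2\eta_0(NJ)^{-\epsilon}\|f\|_{p,q,2}\Big).
\]
The series converges if $3\epsilon<c$ and $6\epsilon<1/q-1/p$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
The negative statements are \eqref{eq:nec} and Proposition~\ref{prop:fail}. For the positive ones we may assume that $\hat f\in C_c^\infty(\Omega)$, since such functions are dense in $\PW^q(\Omega)$ \cite[Lemma 2.6]{BP}.

Let $q\leq p\leq2$, so that $d_c>0$. Summing over the four families of Lemma~\ref{lem:cover}, and using H\"older's inequality and Plancherel's theorem, we get
\[
\int_\Omega\frac{|\hat f|^p}{\omega_\Omega^{d_c}}\lesssim\sum_A|A|^{1-d_c}\int_{\Delta\cap\{b\leq C\}}|\hat f_A|^p\lesssim\sum_A|A|^{p/q'}\|u_A\|_{L^2}^p.
\]
Theorem~\ref{thm:embed} now gives the critical inequality if $p>q$ or $\kappa<1$. The range $2<p\leq q'$ follows by H\"older's inequality from the case $p=2$ and the Hausdorff--Young inequality. As $\omega_\Omega$ is bounded, $d$ may always be decreased. This proves (i) and (iii).

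For (ii), given $d<2-q$, choose $p\in(q,2]$ so close to $q$ that $dp/q\leq d_c(p,q)$. Since $\Omega$ has finite area, the $(p,q,dp/q)$ inequality implies the $(q,q,d)$ inequality.
\end{proof}

For the corollary, and in the next section, we use the admissible cover $\{A_j^i\}$ of $\Omega$ from \cite[Theorem 2.1]{BP}, with base $2$. It consists of parallelograms $A_j^i\subset\Omega$ of bounded overlap, such that $|A_j^i|\approx2^j$ and $\omega_\Omega\approx2^j$ on $A_j^i$.

\begin{proof}[Proof of Corollary~\ref{cor:below}]
It is shown in the proof of \cite[Theorem 3.5]{BP} that the $(p,q,d)$ inequality implies
\[
\Big(\sum|b_{j,i}|^p2^{j(d_c-d)}\Big)^{q/p}\lesssim\sum|b_{j,i}|^q
\]
for all finite sequences whose levels $j$ are sufficiently separated. Hence $\sum_{j,i}2^{js}<\infty$, and so $\omega_\Omega^{s-1}\in L^1$. Conversely, for $s'\leq s$ and $d'=2-q-(s-s')(q-p)/p$, H\"older's inequality gives
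\[
\int_\Omega\frac{|\hat f|^p}{\omega_\Omega^d}\leq\Big(\int_\Omega\frac{|\hat f|^q}{\omega_\Omega^{d'}}\Big)^{p/q}\Big(\int_\Omega\omega_\Omega^{s'-1}\Big)^{1-p/q}.
\]
Apply Theorem~\ref{thm:fourier}(i) if $s'=s$ and $\kappa<1$, and Theorem~\ref{thm:fourier}(ii) if $s'<s$.
\end{proof}

\section{Nehari's theorem for Schatten classes}\label{sec:hankel}

This section proves Theorem~\ref{thm:nehari}.

\subsection{Below the critical exponent}
Let $\{\hat\phi_j^i\}$ be a partition of unity subordinate to $\{A_j^i\}$, with $\sup\|\phi_j^i\|_{L^1}<\infty$. Since the Schatten classes increase with $p$, we may assume that $1<p<2+2/\kappa$. Let $r=p'$. By \cite[Lemma 7.2]{BP}, which is based on the Besov space theory of \cite{BPbesov}, Nehari's theorem holds for $S^p$ provided that
\begin{equation}\label{eq:besov}
\|f\|_{B_{r,r}^{-1/p}(\Omega)}^r=\sum_{j,i}2^{j(1-r)}\|f*\phi_j^i\|_{L^r}^r\lesssim\|f\|_{L^1}^r,\qquad f\in\mathcal F^{-1}C_c^\infty(\Omega).
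\end{equation}

Assign to $A_j^i$ the cap $A=(\rho,v)$ given by Lemma~\ref{lem:cover} for its centre. Then $|A|\lesssim2^j$. Since $A_j^i$ is symmetric and $D_v$ is positive on it, we have $A_j^i\subset\Omega\cap\{\rho D_v\leq C\}$. The latter set has area $O(|A|)$, so each cap is assigned to $O(1)$ parallelograms. On $\Delta\cap\{b\leq C\}$, the multiplier $e^{2\pi b}$ agrees with a fixed Schwartz function. Hence \eqref{eq:unorm} gives
\[
2^{j(1-r)}\|f*\phi_j^i\|_{L^r}^r\lesssim\|u_A\|_{L^r}^r.
\]
As $1/r'=1/p>\kappa/(2+2\kappa)$, estimate \eqref{eq:besov} follows from Theorem~\ref{thm:embed}(iii).

\subsection{Above the critical exponent}
Let $\kappa>0$ and $p>2+2/\kappa$, and choose $0<a<a'<\kappa$ with $p>2+2/a$. If Nehari's theorem held for $S^p$, the closed graph theorem would provide symbols with
\begin{equation}\label{eq:closed}
\|\Psi\|_{L^\infty}\lesssim\|\Ha_\phi\|_{S^p}.
\end{equation}

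We first find many caps of one type. Rotate $\Omega$ so that $E\cap[-1,1]$ has Assouad dimension $\kappa$. There are then intervals $V\subset[-1,1]$ and numbers $\delta\leq|V|$ such that $E\cap V$ contains $N_0$ points that are $\delta$-separated, with $N_0(\delta/|V|)^{a'}$ as large as we please. In particular, $|V|/\delta$ is as large as we please. The set $V_\delta=\{v\in V:\dist(v,E)\leq\delta\}$ has measure $\gtrsim N_0\delta$. Fix $\rho$ so that $w(\rho,\cdot)\leq2\delta$ on $V_\delta$, and take a maximal separated family of caps $(\rho,v)$ with $v\in V_\delta$. By \eqref{eq:fill},
\[
\sum_A\Big(\frac{w_A}{|V|}\Big)^{a'}\geq\frac{(2\delta)^{a'-1}}{|V|^{a'}}\sum_Aw_A\gtrsim N_0\Big(\frac\delta{|V|}\Big)^{a'}.
\]
If there were at most $(|V|/w)^a$ caps of each type $(\rho,w)$, the left side would be bounded. So some type, with $w\leq2\delta$, has more. By Lemma~\ref{lem:count}(ii) with $K=2$ and $L=0$, we obtain a family $\mathcal B$ of
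\[
N\gtrsim(|V|/w)^a
\]
caps of this type for which the sets $C_A=\Omega\cap\{\rho D_v\leq2\}$ are pairwise disjoint. Here $N$ can be made arbitrarily large.

Pick $v_0\in V$, and let
\[
\mathcal R=\Big\{(\xi,\tau):|\xi|\leq\frac{c_0}{4\rho|V|},\ |\tau-v_0\xi|\leq\frac{c_0}{4\rho}\Big\}.
\]
If $\Lambda_Ax_A$ is the centre of $Q_A$, then $\Lambda_A(x_A+\mathcal R)\subset Q_A$ for every $A\in\mathcal B$. Let $\hat\psi\geq0$ be a linear image of a fixed bump function, supported in $\mathcal R$ and of integral $1$. Then $\|\psi\|_{L^1}\approx\|\psi\|_{L^2}^2\approx|\mathcal R|^{-1}$. Define $\phi$ by
\[
\hat\phi=\sum_{A\in\mathcal B}\pm\hat\psi(\cdot-2x_A).
\]
By averaging, the signs can be chosen so that $\|\phi\|_{L^1}\leq N^{1/2}\|\psi\|_{L^1}$. The bumps have disjoint supports in $2\Omega$. Every bounded symbol $\Psi$ of $\Ha_\phi$ therefore satisfies
\[
N\|\psi\|_{L^2}^2=\langle\phi,\Psi\rangle\leq N^{1/2}\|\psi\|_{L^1}\|\Psi\|_{L^\infty},
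\]
so that $\|\Psi\|_{L^\infty}\gtrsim N^{1/2}$.

On the other hand, if $x,y\in\Omega$ and $x+y\in2x_A+\mathcal R$, then $\rho D_v(x)+\rho D_v(y)\leq2$, and hence $x,y\in C_A$. On the Fourier side, $\Ha_\phi$ is thus an orthogonal sum of operators on the spaces $L^2(C_A)$. Each has norm at most $1$, and squared Hilbert--Schmidt norm at most $|C_A|\,\|\psi\|_{L^2}^2\lesssim|V|/w$. Since $p>2$,
\[
\|\Ha_\phi\|_{S^p}^p\lesssim N\,\frac{|V|}w\lesssim N^{1+1/a}.
\]
As $(1+1/a)/p<1/2$, this contradicts \eqref{eq:closed} for large $N$. The proof of Theorem~\ref{thm:nehari} is complete. \qed

\end{document}
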